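# The cubic moment of Hecke L-functions of a single weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, as $k\to\infty$ through multiples of 4,
$$\sum_f\omega_fL(\tfrac12,f)^3=\tfrac83\log^3k+O\big((\log k)^{8/3}(\log\log k)^4\big),$$
where $f$ runs over the Hecke eigenforms of level one and weight $k$, and $\omega_f$ is the harmonic weight. No average over $k$ is taken. The moment is reduced to an oscillatory integral of four Dirichlet polynomials attached to $\zeta(s)$. The main tool is a new bilinear estimate, proved by iterating commutators of unitary operators.

## 1. Introduction

Let $k$ be a large multiple of 4, and let $f$ run over the normalized Hecke eigenforms in $S_k(SL_2(\mathbb Z))$, with Hecke eigenvalues $\lambda_f(n)$. We study the moments
$$C_j(k)=\sum_f\omega_fL(\tfrac12,f)^j,\qquad \omega_f=\frac{2\pi^2}{(k-1)L(1,\mathrm{sym}^2f)}.\tag{1.1}$$
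The conjectures of Keating–Snaith [KS] and Conrey–Farmer–Keating–Rubinstein–Snaith [CFKRS] predict that $C_j(k)$ is asymptotic to a constant times $(\log k)^{j(j-1)/2}$. The known cases are as follows.

a) $j=1,2$. Asymptotic formulas hold with a power saving; see Balkanova–Frolenkov [BF].

b) $j=3$, with a further average. For the analogous moment of Maass forms Ivić [I] proved an asymptotic formula, and Qi [Q] obtained one in spectral windows of length $T^\varepsilon$ at height $T$. A single weight corresponds to a window of bounded length.

c) $j=3$, for a single weight. Following the method of Conrey–Iwaniec [CI], Peng [P] proved $C_3(k)\ll k^\varepsilon$. Frolenkov [F] expressed $C_3(k)$ as the predicted main term plus a weighted fourth moment of $\zeta(s)$, and deduced $C_3(k)\ll\log^{9/2}k$. To my knowledge, neither the asymptotic formula nor an upper bound of the right order has been proved.

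This paper settles case c). The link between cubic moments and the fourth moment of $\zeta(s)$ is due to Motohashi [Mo]. Here it leads to an integral of the shape $k^{-1}\int_{t\asymp k}|\zeta(\frac12+it)|^4e^{ik\Phi(t/k)}dt$. Its trivial bound $\log^4k$ exceeds the main term, so we must find cancellation beyond the mean value theorem for Dirichlet polynomials.

De Faveri and Pandey [FP] recently went beyond the mean value bound for certain exponential sums with square-root phases. We need a different estimate, valid for polynomials whose length is below the critical one by a factor of only $k^{o(1)}$. We obtain it by repeatedly doubling the order of a commutator, a device familiar from the Solovay–Kitaev algorithm [DN] and from Dolgopyat's work on compact groups [D].

The results are stated in Section 2. Sections 3 and 4 contain lemmas on unitary operators and on Poisson brackets, and the bilinear estimate is proved in Section 5. Section 6 transforms the cubic moment, and Section 7 completes the proof.

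## 2. The cubic moment and a bilinear estimate – notation and results

For large $T$ we put
$$\mathcal L=\log T,\qquad \Lambda=\mathcal L^{2/3}\log\mathcal L,\qquad Z=e^\Lambda.\tag{2.1}$$
The letters $C,c$ denote positive constants, not always the same, and $\mathbb E$ denotes an average over a finite set.

**THEOREM 1.** *As $k\to\infty$ through multiples of 4,*
$$C_3(k)=\tfrac83\log^3k+O\big((\log k)^{8/3}(\log\log k)^4\big).\tag{2.2}$$

The constant $\frac83$ is the predicted one. The conjectured lower order terms are smaller than our error term.

**THEOREM 2.** *Fix $A\ge1$ and put $\eta=\mathcal L^{-A}$. Let $\phi$ be a real function on $(0,1)$ such that, with a fixed sign,*
$$\phi'(\tau)=\pm2\,\mathrm{arccosh}(1/\tau).\tag{2.3}$$
*Let $M\le T/Z$, let $a_m,b_m$ be complex numbers supported on $\eta M\le m\le M$, and let $J\subset[\eta T,(1-\eta)T]$ be an interval. Then for $T\ge T_0(A)$,*
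$$\Big|\int_Je^{-iT\phi(t/T)}\sum_ma_mm^{-it}\,\overline{\sum_nb_nn^{-it}}\,dt\Big|\le\eta T\|a\|_2\|b\|_2.\tag{2.4}$$

We shall use the mean value theorem of Montgomery–Vaughan [MV]. If the real numbers $\lambda_j$ are distinct and $\delta_j=\min_{l\ne j}|\lambda_j-\lambda_l|$, then
$$\int_J\Big|\sum_jc_je^{-i\lambda_jt}\Big|^2dt\ll\sum_j|c_j|^2(|J|+\delta_j^{-1}).\tag{2.5}$$
We also use Weyl's bound $\zeta(\frac12+it)\ll(1+|t|)^{1/6+\varepsilon}$, and
$$\int_U^{U+H}|\zeta(\tfrac12+it)|^4dt\ll H\log^4U+U^{2/3+\varepsilon}\qquad(0\le H\ll U).\tag{2.6}$$
The latter follows from the bound $O(U^{2/3+\varepsilon})$ for the error term in the fourth moment, proved by spectral theory in [IM].

## 3. Products of unitary operators

**Lemma 1.** *Let $g(\alpha)$ be a finite family of unitary operators and $v$ a unit vector. With $\gamma=g(\alpha')g(\alpha'')^{-1}$ we have*
$$\|\mathbb E_\alpha g(\alpha)v\|^4\le\mathbb E_{\alpha',\alpha''}\big\|\mathbb E_\alpha\gamma^{-1}g(\alpha)^{-1}\gamma g(\alpha)v\big\|.\tag{3.1}$$

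**Proof.** Put $G=\mathbb E_\alpha g(\alpha)$, so that $GG^*=\mathbb E\gamma$. By Cauchy's inequality,
$$\|Gv\|^4\le\|G^*Gv\|^2\le\mathbb E_\alpha\|G^*g(\alpha)v\|^2=\mathbb E_{\alpha',\alpha''}\big\langle\mathbb E_\alpha g(\alpha)^{-1}\gamma g(\alpha)v,v\big\rangle.$$
This gives (3.1), since $\gamma^{-1}$ preserves norms. ∎

The next lemma is a form of the commutator bound for product formulas in [CSTWZ].

**Lemma 2.** *Let $X_1,\dots,X_\ell$ be bounded skew-adjoint operators, all of whose iterated commutators with $N+1$ entries have norm at most $K$. Suppose that $g(y)=e^{yX_1}\cdots e^{yX_\ell}$ equals $1+y^NX+O(y^{N+1})$ as $y\to0$. Then for $y\geq0$,*
$$\|g(y)-\exp(y^NX)\|\le(\ell y)^{N+1}K.$$

**Proof.** We have $g'g^{-1}=\sum_je^{y\,\mathrm{ad}X_1}\cdots e^{y\,\mathrm{ad}X_{j-1}}X_j$. Expand the exponentials by Taylor's formula, from the inside out, stopping whenever the total degree in $y$ reaches $N$. Each $e^{y\,\mathrm{ad}X_i}$ is an isometry, so the remainders have total norm at most $\ell(\ell y)^NK/N!$. The terms of degree less than $N$ add up to $Ny^{N-1}X$, by hypothesis. As $g$ is unitary, $X$ is skew-adjoint. The lemma follows on integrating the derivative of $\exp(-y^NX)g(y)$. ∎

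We now work in $L^2(\mathbb R)$, with variable $x$, and put $p=(iT)^{-1}d/dx$. For $z\in\mathbb R^2$ let $W(z)=e^{i(z_1x+z_2p)}$. Then
$$W(z)v(x)=e^{iz_1(x+z_2/2T)}v(x+z_2/T),$$
and, with $z\wedge z'=z_1z_2'-z_2z_1'$,
$$[iTW(z),iTW(z')]=2T\sin\Big(\frac{z\wedge z'}{2T}\Big)\,iTW(z+z').\tag{3.2}$$
For $H(x,\tau)=\int e^{i(z_1x+z_2\tau)}d\mu(z)$, where $\mu$ is a finite measure, define the Weyl operator and norms
$$\mathrm{Op}\,H=\int W(z)\,d\mu(z),\qquad|H|_j=\int(1+|z|)^jd|\mu|(z).$$
The Poisson bracket is $\{H,H'\}=H_\tau H'_x-H_xH'_\tau$.

**Lemma 3.** (i) *We have $\|[\mathrm{Op}\,H,\mathrm{Op}\,H']\|\le|H|_1|H'|_1/T$, and*
$$\|(\mathrm{Op}\,H-H(x_0,\tau_0))v\|\le|H|_1\big(\|(x-x_0)v\|+\|(p-\tau_0)v\|\big).$$

(ii) *Let $\vartheta$ be real and smooth, with $\vartheta'$ compactly supported. Up to operators of norm $O(T^{-2}|H|_3\sup|\vartheta'''|)$,*
$$e^{-iT\vartheta(x)}(\mathrm{Op}\,H)e^{iT\vartheta(x)}=\mathrm{Op}\,H(x,\tau+\vartheta'(x)),$$
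$$e^{iT\vartheta(p)}(\mathrm{Op}\,H)e^{-iT\vartheta(p)}=\mathrm{Op}\,H(x+\vartheta'(\tau),\tau).$$

(iii) *Let $n\le\mathcal L^{1/2}$, and let $H_1,\dots,H_n$ satisfy $|H_l|_j\le\mathcal L^{C(j+1)}$ for $j\le\mathcal L/2$. Let $X$ be an iterated commutator of the $n$ operators $iT\,\mathrm{Op}\,H_l$, and $H$ the corresponding iterated Poisson bracket. Then*
$$T^{-1}\|X\|+T\|X-iT\,\mathrm{Op}\,H\|+|H|_1\le\mathcal L^{O(n)}.$$

**Proof.** Part (i) follows from (3.2) and the inequality $\|(e^{iS}-1)v\|\le\|Sv\|$ for self-adjoint $S$.

For the first formula in (ii), the conjugation multiplies $W(z)$ by
$$e^{iT(\vartheta(x+z_2/T)-\vartheta(x))}=e^{iz_2\vartheta'(x+z_2/2T)}+O(T^{-2}|z_2|^3\sup|\vartheta'''|).$$
The main term gives the stated operator. The second formula is the same computation after a Fourier transform.

For (iii), let $\mu_l$ be the measure of $H_l$ and $z^{(l)}$ its variable, and put $\Sigma=\sum_l(1+|z^{(l)}|)$. By (3.2), $X$ is the integral of $iTW(\sum_l z^{(l)})$ times $n-1$ factors $2T\sin(w/2T)$, each with $|w|\le\Sigma^2$. Replacing each factor by $w$ gives $iT\,\mathrm{Op}\,H$, and changes the product by at most $nT^{-2}\Sigma^{2n+2}$. Finally, $\int\Sigma^{2n+2}\prod_l d|\mu_l|\le\mathcal L^{O(n)}$ by the multinomial theorem. ∎

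## 4. Iterated Poisson brackets

Let $s_0,s_1,\dots$ be independent variables, and put
$$\sigma_j=\frac{2s_j}{1+s_j^2},\qquad\partial_j=\frac{\partial}{\partial\sigma_j}=\frac{(1+s_j^2)^2}{2(1-s_j^2)}\frac{\partial}{\partial s_j},\qquad D=\sum_j\partial_j,\qquad E=\sum_j\sigma_j\partial_j.$$
Define rational functions $R_i(s_0,\dots,s_{2i})$ by $R_0=s_0^2$ and
$$K_i=R_i|_{s_0=s_{2i+1}}-R_i|_{s_0=s_{2i+2}},\qquad R_{i+1}=DK_i\cdot(2^i+E)R_i-(2^i+E)K_i\cdot DR_i.\tag{4.1}$$

**Lemma 4.** *For $r\ge1$ we have*
$$\partial_0R_r=2^{-2^r}P\prod_{j=0}^{2r}(1-s_j^2)^{-e_j},$$
*where $P$ is a non-zero polynomial with integer coefficients and $\deg_{s_j}P\le4e_j$. Here $e_0\ll r$, and $e_j\ll r2^{r-i}$ for $j\in\{2i+1,2i+2\}$.*

**Proof.** Consider fractions with integral numerator and denominator $\prod(1-s_j^2)^{e_j}$, whose numerator has degree at most $4e_j$ in each $s_j$. Multiplying two such fractions adds the exponents $e_j$. The operators $2D$ and $E$ preserve the class and raise each exponent by 2.

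By induction, $2^{2^i-1}R_i$ lies in this class, with $e_0=2i+1$. The variables $s_{2i+1},s_{2i+2}$ enter $R_{i+1}$ with exponent $2i+3$, and each later step replaces their exponent $e$ by $2e+4$. This proves everything except $P\ne0$.

We claim that, as a function of $s_0$, at each of the points $s_0=\pm1$ the function $R_i$ has a pole of order at most $2i$, and $\partial_0R_i$ has a pole of order exactly $2i+1$. This is clear for $i=0$. Assume it for $i$. By (4.1),
$$R_{i+1}=b(\sigma_0)\,\partial_0R_i+\tilde R,\qquad b(\sigma_0)=\sigma_0DK_i-(2^i+E)K_i,$$
where $\tilde R$ has poles of order at most $2i$ at $s_0=\pm1$.

Regard $b(\pm1)$ as a function of $s_{2i+1}$ near $\mp1$. Its term $(\pm1-\sigma_{2i+1})\partial_{2i+1}K_i$ has a pole of order exactly $2i+1$, and its other terms have poles of order at most $2i$. Hence $b(\pm1)\ne0$. So $R_{i+1}$ has poles of order exactly $2i+1$ at $s_0=\pm1$, and $\partial_0R_{i+1}$ has poles of order $2i+3$. ∎

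The *height* of a polynomial is the largest modulus of its coefficients.

**Lemma 5.** *Let $Q$ be a polynomial in one variable, of degree at most $d$ and height $\mathfrak h$. Let $0<\kappa\le1\le S$. If $|s|\le S$ and $s$ is at distance at least $\kappa$ from every root of $Q$, then $|Q(s)|\ge\mathfrak h(\kappa/4S)^d$.*

**Proof.** Each root $z$ satisfies $|s-z|\ge(\kappa/2S)\max(1,|z|)$. Also $\mathfrak h\le2^d|a|\prod\max(1,|z|)$, where $a$ is the leading coefficient. ∎

## 5. Proof of the bilinear estimate

In this section constants may depend on $A$. Normalize $\|a\|_2=\|b\|_2=1$, and suppose that (2.4) fails.

Choose $N=2^r$ and $y_0$ such that
$$Ty_0^N=Z^{1/50},\qquad Z^{-1/2}\le y_0\le Z^{-1/4}.$$
Then $N\asymp\mathcal L/\Lambda$ and $r\ll\log\mathcal L$, so
$$r4^r\log\mathcal L\ll\mathcal L^{2/3}=o(\Lambda).\tag{5.1}$$
In particular $\mathcal L^{O(r4^r)}=Z^{o(1)}$.

Call a function *tame* if its derivatives of each order $j\le\mathcal L$ are bounded by $\mathcal L^{C(j+1)}$. Using Gevrey cut-offs, choose a real tame function $\psi$, supported in $|x|\le5\log(1/\eta)$ and equal to $e^x$ for $|x|\le4\log(1/\eta)$. Likewise modify $\phi$ outside $[\eta/2,1-\eta/2]$, so that $\phi'$ is tame on $\mathbb R$ and supported in $[0,1]$. Put
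$$u(\alpha)=e^{iT\alpha\psi(x)},\qquad U=e^{iT\phi(p)},\qquad h=2\pi M/T\le2\pi/Z.$$

*Two almost invariant vectors.* Let $0\le\varpi_1\le1$ be a smooth function supported in $J/T$, equal to 1 except within $\eta^2$ of the endpoints, with $\varpi_1^{(j)}\ll_j\eta^{-2j}$. Let $\varpi_2\in C_c^\infty(\mathbb R)$ be fixed and equal to 1 on $[0,1]$. Write $\check\varpi(y)=\frac1{2\pi}\int\varpi(\tau)e^{i\tau y}d\tau$, and set
$$v_1(x)=T^{1/2}\sum_ma_m\check\varpi_1\big(T(x-\log(m/M))\big).$$
Define $v_2$ in the same way from $b_m$ and $\varpi_2$.

The Fourier transform of $v_1$ is $T^{-1/2}\varpi_1(t/T)\sum a_m(m/M)^{-it}$. By Plancherel's formula and (2.5), $\|v_j\|\ll1$. Moreover $2\pi T\langle v_1,Uv_2\rangle$ differs from the integral in (2.4) by $O(\eta^2T)$. Thus $|\langle v_1,Uv_2\rangle|\gg\eta$.

If $\alpha\in h\mathbb Z$, then $u(\alpha)$ equals 1 at all the points $\log(m/M)$ that occur. These points are at least $1/T$ apart, and $y\check\varpi_j(y)\ll\mathcal L^C(1+y^2)^{-1}$. Hence
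$$\|(u(\alpha)-1)v_j\|\le|\alpha|\mathcal L^C\qquad(\alpha\in h\mathbb Z,\ j=1,2).\tag{5.2}$$

*A family close to the identity.* Put $\tilde u(\beta)=Uu(\beta)U^{-1}$, and let $\beta,\beta'$ run over $h\mathbb Z\cap[0,y_0]$. By (5.2) for $v_2$, we have $\|\mathbb E_\beta\tilde u(-\beta)v_1\|\gg\eta$. On squaring,
$$\mathbb E_{\beta,\beta'}\langle\tilde u(\beta-\beta')v_1,v_1\rangle\gg\eta^2.$$
The pairs with $|\beta-\beta'|<\eta^3y_0$ contribute $O(\eta^3)$. So we may fix $y$ with
$$\eta^3y_0\le y\le y_0,\qquad|\langle\tilde u(y)v_1,v_1\rangle|\gg\eta^2.$$
Note that $Y:=Ty^N=Z^{1/50+o(1)}$.

Let $\rho=\mathcal L^{-C}\le\eta^3$ be so small that the right side of (5.2) is at most $\eta^3$ for $|\alpha|\le\rho$. From now on, all averages in $\alpha$ are over $h\mathbb Z\cap[0,\rho]$. Put
$$H_\alpha(x,\tau)=\psi\big(x+\phi'(\tau+\alpha\psi'(x))\big),\qquad g_0(\alpha)=\exp(iTy\,\mathrm{Op}\,H_\alpha).$$
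By the chain rule, the derivatives of $H_\alpha$ in $x,\tau,\alpha$ of order $j\le\mathcal L-1$ are at most $\mathcal L^{C(j+1)}$. Also $H_\alpha-\psi(x)$ is supported in a square of side $\mathcal L^C$. Hence $H_\alpha$ satisfies the hypothesis of Lemma 3(iii).

By Lemma 3(ii), $g_0(\alpha)$ differs from $u(-\alpha)\tilde u(y)u(\alpha)$ by $O(\mathcal L^C/T)$. So (5.2) for $v_1$ gives
$$|\langle G_0v_1,v_1\rangle|\gg\eta^2,\qquad G_0=\mathbb E_\alpha g_0(\alpha).\tag{5.3}$$

*Localization.* Let $\lambda=Z^{-1/20}$. Take a real smooth $\chi_0$, supported in $[-1,1]$, with $\sum_j\chi_0(t-j)^2=1$. Put
$$\Pi_{jl}=\chi_0(x/\lambda-l)\,\chi_0(p/\lambda-j),\qquad v_{jl}=\Pi_{jl}v_1.$$
Then $\sum\Pi_{jl}^*\Pi_{jl}=1$, so $\langle G_0v_1,v_1\rangle=\sum\langle\Pi_{jl}G_0v_1,v_{jl}\rangle$.

We have $v_{jl}=0$ unless $\lambda j\in[\eta-\lambda,1-\eta+\lambda]$. The terms with $\lambda l\notin[\log\eta-1,1]$ contribute $O(1/T)$ in all. Indeed, $\chi_0(p/\lambda-j)v_1$ has the same shape as $v_1$, with a cut-off whose derivatives of each fixed order are $T^{o(1)}$.

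There remain $n_0\ll\lambda^{-2}\mathcal L$ pairs $(j,l)$. For each of them Lemma 3(i) gives $\|[\Pi_{jl},G_0]\|\le y\lambda^{-1}\mathcal L^C$, and the sum of these bounds is at most $Z^{-1/10+o(1)}$. Since $\sum\|v_{jl}\|^2\ll1$, it follows from (5.3) that some pair satisfies
$$|\langle G_0v_{jl},v_{jl}\rangle|\ge\eta^3(\|v_{jl}\|^2+1/n_0).$$
In particular $\|v_{jl}\|\geq Z^{-1}$. Put $v=v_{jl}/\|v_{jl}\|$, $x_0=\lambda l$ and $\tau_0=\lambda j$. Then
$$\|G_0v\|\ge\eta^3,\qquad\|(x-x_0)v\|+\|(p-\tau_0)v\|\ll\lambda.\tag{5.4}$$
For the last term, write $(p-\tau_0)\chi_0(p/\lambda-j)=\chi_1(p)\chi_0(p/\lambda-j)$ with a smooth $\chi_1\ll\lambda$. Commuting $p$ and $\chi_1(p)$ with $\chi_0(x/\lambda-l)$ costs only $O(1/T\lambda)$.

Near $(x_0,\tau_0)$ the modifications of $e^x$ and $\phi$ play no role. There, by (2.3),
$$H_\alpha=e^xs^2,\qquad s=e^{\phi'(\sigma)/2},\qquad\sigma=\tau+\alpha e^x=\frac{2s}{1+s^2}.\tag{5.5}$$
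Write $s(\alpha)$ for the value of $s$ at $(x_0,\tau_0)$. It is monotonic in $\alpha$, and $0<s(\alpha)\le4/\eta$ and $|s'(\alpha)|\gg\eta$.

Suppose that $Z^{-1/2}\le\delta\le1$ and that $Q\ne0$ is a polynomial of degree $d\le\mathcal L$ and height $\mathfrak h$. Lemma 5 with $\kappa=\delta\rho\eta\mathcal L^{-2}$ shows that
$$|Q(s(\alpha))|\ge\mathfrak h\,(\delta\mathcal L^{-C})^d\tag{5.6}$$
outside at most $d$ intervals, which contain a proportion $O(\delta/\mathcal L)$ of the points $\alpha$.

*The iteration.* We shall choose $\alpha_1,\dots,\alpha_{2r}$ successively, and define
$$\gamma_i=g_i(\alpha_{2i+1})g_i(\alpha_{2i+2})^{-1},\qquad g_{i+1}(\alpha)=\gamma_i^{-1}g_i(\alpha)^{-1}\gamma_ig_i(\alpha),\qquad G_i=\mathbb E_\alpha g_i(\alpha).$$
Let $\delta_0=\eta^3$ and $\delta_{i+1}=\delta_i^4/2$. Then $\log(1/\delta_i)\ll4^i\log\mathcal L$, and $\delta_r=Z^{-o(1)}$ by (5.1).

Suppose that $\|G_iv\|\ge\delta_i$. By Lemma 1, a proportion at least $\delta_{i+1}$ of the pairs $(\alpha_{2i+1},\alpha_{2i+2})$ give $\|G_{i+1}v\|\ge\delta_{i+1}$.

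As the $\alpha_j$ are chosen, we substitute $s_j=s(\alpha_j)$ in the polynomial $P$ of Lemma 4. Before substituting $s_j$, pick a monomial in the other remaining variables whose coefficient, a polynomial in $s_j$, has maximal height. Apply (5.6) to this coefficient with $\delta=\delta_{i+1}$, for $j=2i+1$ and then for $j=2i+2$. This excludes a proportion $O(\delta_{i+1}/\mathcal L)$ of the pairs.

We can therefore choose a pair for which $\|G_{i+1}v\|\ge\delta_{i+1}$ and the logarithm of the height drops by at most $O(r2^{r-i}\cdot4^i\log\mathcal L)$. The initial height is at least 1. Summing over $i<r$ and using (5.1), we arrive at
$$\|G_rv\|\ge\delta_r,\qquad\text{height of }P(s_0,s(\alpha_1),\dots,s(\alpha_{2r}))\ge Z^{-o(1)}.\tag{5.7}$$

*The contradiction.* Keep $\alpha_1,\dots,\alpha_{2r}$ fixed, and regard $g_r(\alpha)$ as a function of $y$. It is a product of $6^r$ exponentials.

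If $g=1+y^nX+\cdots$ and $g'=1+y^nX'+\cdots$, then $g^{-1}g'^{-1}gg'=1+y^{2n}[X,X']+\cdots$. Hence $g_r(\alpha)=1+y^NX_r(\alpha)+O(y^{N+1})$ as $y\to0$, where
$$X_0(\alpha)=iT\,\mathrm{Op}\,H_\alpha,\qquad X_{i+1}(\alpha)=[X_i(\alpha_{2i+1})-X_i(\alpha_{2i+2}),X_i(\alpha)].$$
Thus $X_r(\alpha)$ is a signed sum of $2^{N-1}$ commutators with $N$ entries.

Define $H^{(i)}_\alpha$ by the same recursion with Poisson brackets, starting from $H_\alpha$. Returning to our chosen $y$, Lemmas 2 and 3(iii) give
$$\|g_r(\alpha)-\exp(iY\,\mathrm{Op}\,H^{(r)}_\alpha)\|\le YyZ^{o(1)},\qquad|H^{(r)}_\alpha|_1\le Z^{o(1)}.$$
Put $\Theta(\alpha)=YH^{(r)}_\alpha(x_0,\tau_0)$. By Lemma 3(i) and (5.4),
$$\|g_r(\alpha)v-e^{i\Theta(\alpha)}v\|\le Y(y+\lambda)Z^{o(1)}\le Z^{-1/40}.\tag{5.8}$$

Near $(x_0,\tau_0)$, write $\alpha_0=\alpha$ and $\sigma_j=\tau+\alpha_je^x$. On a function $e^{nx}R(s_0,s_1,\dots)$, the derivatives $\partial/\partial\tau$ and $\partial/\partial x$ act on $R$ as $D$ and $n+E-\tau D$. The terms with $\tau D$ cancel in a Poisson bracket. Comparing (5.5) with (4.1), we find $H^{(i)}_\alpha=e^{2^ix}R_i$. Therefore
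$$\Theta'(\alpha)=Ye^{(N+1)x_0}\,\partial_0R_r .$$

Now use Lemma 4, (5.7), and (5.6) with $\delta=\delta_r$. Outside $O(r)$ intervals, containing a proportion $O(\delta_r/\mathcal L)$ of the points, they give $|\Theta'|\ge Z^{1/50-o(1)}$.

On the other hand, Leibniz's rule gives $|\Theta'|\le Y\mathcal L^{O(N)}$, so $h\Theta'=o(1)$. Since $\Theta'$ is a rational function of $s(\alpha)$ of degree $O(r)$, it has $O(r)$ intervals of monotonicity. The Kusmin–Landau inequality yields
$$\mathbb E_\alpha e^{i\Theta(\alpha)}\ll\delta_r/\mathcal L+Z^{-1/60}.$$
With (5.8), this shows that $\|G_rv\|=o(\delta_r)$, contrary to (5.7). Theorem 2 is proved. ∎

## 6. The cubic moment as an oscillatory integral

From now on $T=(k-1)/4$ and $\nu=k/2-1$. We start from Kuznetsov's formula for the twisted second moment [BF, Theorem 4.2 and §5.1]. At the central point it reads
$$\begin{aligned}\sum_f\omega_f\lambda_f(l)L(\tfrac12,f)^2={}&\frac{2d(l)}{\sqrt l}\Big(2\frac{\Gamma'}{\Gamma}\big(\tfrac k2\big)-2\Gamma'(1)-\log(4\pi^2l)\Big)\\&+\frac4{\sqrt l}\sum_{m+n=l}d(m)d(n)Q_\nu\Big(\frac{m-n}{m+n}\Big)+\frac8{\sqrt l}\sum_{n\ge1}d(n)d(n+l)Q_\nu\Big(1+\frac{2n}l\Big).\end{aligned}\tag{6.1}$$
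Here $m,n\ge1$, and $Q_\nu$ is the Legendre function of the second kind, which is even on $(-1,1)$. The kernel called $\phi(x)$ in [BF] is $4Q_\nu(1-2x)$: it solves Legendre's equation, is symmetric about $x=\frac12$, and is asymptotic to $-2\log x$ at 0.

For $y>0$ we have
$$Q_\nu(\cosh y)=e^{-ky/2}\int_0^\infty\frac{e^{-ku/2}\,du}{\sqrt{(1-e^{-u})(1-e^{-u-2y})}}.$$
Thus the last sum in (6.1) is $O(\exp(-k^{1/3}))$ for $l\le k^{11/10}$.

For $0<\theta<\pi$, the value $Q_\nu(\cos\theta)$ is the real part of the same expression at $y=i\theta$. Since $|1-e^{-u-2i\theta}|\gg\sin\theta$, expansion at $u=0$ gives
$$Q_\nu(\cos\theta)=\sqrt{\frac\pi{k\sin\theta}}\cos\Big(2T\theta+\frac\pi4\Big)+O\big((k\sin\theta)^{-3/2}\big).\tag{6.2}$$

For the third factor we use the approximate functional equation
$$L(\tfrac12,f)=2\sum_l\frac{\lambda_f(l)}{\sqrt l}V(l),\qquad V(l)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(k/2+s)}{\Gamma(k/2)}(2\pi l)^{-s}e^{s^2}\frac{ds}s.$$
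Here $l^jV^{(j)}(l)\ll_{j,B}(1+l/k)^{-B}$, so the range $l>k^{11/10}$ is negligible.

The first term of (6.1) contributes four times the residue at $s=0$ of
$$\big((2\log k+O(1))\zeta^2(1+s)+(\zeta^2)'(1+s)\big)\frac{\Gamma(k/2+s)}{\Gamma(k/2)(2\pi)^s}\frac{e^{s^2}}s,$$
up to $O(1)$. This is $4(1-\frac13)\log^3k+O(\mathcal L^2)$. The error term in (6.2) contributes $O(k^{-1/3})$.

With $\xi=\log(n/m)$, the angle in (6.1) is $\theta(\xi)=2\arctan e^{\xi/2}$, and $\sin\theta=1/\cosh(\xi/2)$. Hence
$$C_3(k)=\tfrac83\log^3k+4\sqrt{\pi/k}\;\mathrm{Re}\,(e^{i\pi/4}\mathcal S)+O(\mathcal L^2),\tag{6.3}$$
where
$$\mathcal S=\sum_{m,n\ge1}\frac{d(m)d(n)}{\sqrt{mn}}V(m+n)\Psi\Big(\log\frac nm\Big),\qquad\Psi(\xi)=\frac{e^{2iT\theta(\xi)}}{\sqrt{\cosh(\xi/2)}}.$$
It remains to prove that
$$\mathcal S\ll T^{1/2}\Lambda^4.\tag{6.4}$$

Write $m=n_1n_2$ and $n=n_3n_4$, and make smooth dyadic partitions $n_j\asymp N_j$. We call $\mathbf N=(N_1,\dots,N_4)$ a *box*. Only the $O(\mathcal L^4)$ boxes with $N_1N_2,N_3N_4\le T^{11/10}$ matter.

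We also split $\Psi$ smoothly into *pieces*, each with a parameter $\Delta$:

- one piece with $|\xi|\ll T^{-1/3}$, for which $\Delta=T^{-2/3}$;
- dyadic pieces with $\pm\xi\asymp\Delta^{1/2}$, where $T^{-2/3}\le\Delta\le1$;
- pieces with $|\pm\xi-j|\le1$, for integers $2\le j\le\frac{11}{10}\mathcal L+O(1)$, for which $\Delta=e^{-j/2}$.

Each dyadic range of $\Delta$ contains $O(1)$ pieces. A piece meets a box only if $N_3N_4/N_1N_2\asymp e^\xi$ on the piece, and we keep only such pairs.

Let $\hat\Psi(t)=\int\Psi(\xi)e^{-it\xi}d\xi$ now denote the transform of one piece. We have $2\theta'(\xi)=1/\cosh(\xi/2)$. Let $J$ be the interval of those $t$ within $c\Delta T+T^{2/5}$ of a value of $T/\cosh(\xi/2)$ on the piece. Then $|J|\ll\Delta T+T^{2/5}$, and $t\asymp T_1$ on $J$. Here $T_1=\Delta T$ for pieces of the third kind, and $T_1=T$ otherwise.

Integration by parts gives $\hat\Psi(t)\ll_B(T+|t|)^{-B}$ outside $J$. The second derivative test, or the trivial bound for the first piece, gives
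$$\hat\Psi(t)\ll T^{-1/2}\Delta^{-1/4}.\tag{6.5}$$

The function $V(n_1n_2+n_3n_4)$ has bounded derivatives of every order in the variables $\log n_j$, so Fourier inversion separates these variables. The contribution of a piece and a box thus becomes an average of integrals
$$\int_J\hat\Psi(t)S_1(t)S_2(t)\overline{S_3(t)S_4(t)}\,dt,\qquad S_j(t)=\sum_nw_j(n/N_j)n^{-1/2-it}.\tag{6.6}$$
The $w_j$ are smooth and supported in a fixed compact subset of $(0,\infty)$. Our bounds will involve only finitely many of their derivatives, so we may treat them as fixed.

Write $w_j(u)=\int\tilde w_j(y)u^{-iy}dy$. Mellin inversion gives, for $t\in J$,
$$S_j(t)=\int\tilde w_j(y)N_j^{iy}\zeta(\tfrac12+it+iy)\,dy+O(T^{-10}),\tag{6.7}$$
the residue at the pole of $\zeta$ being negligible. Hence $S_j\ll T^{1/6+\varepsilon}$, and (2.6) gives
$$\int_J|S_j|^4dt\ll\Delta T\mathcal L^4+T^{2/3+\varepsilon}.$$
By (6.5), all the pieces with $\Delta<\mathcal L^{-8}$ together contribute
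$$\ll\mathcal L^4\sum_{\Delta<\mathcal L^{-8}}T^{-1/2}\Delta^{-1/4}(\Delta T\mathcal L^4+T^{2/3+\varepsilon})\ll T^{1/2}\mathcal L^2.\tag{6.8}$$

## 7. Proof of the asymptotic formula

Fix a piece with $\Delta\ge\mathcal L^{-8}$. Then $J\subset[c\Delta T,(1-c\Delta)T]$ and $|J|\ll\Delta T$, and every box under consideration satisfies
$$\mathcal L^{-17}\le N_3N_4/N_1N_2\le\mathcal L^{17}.\tag{7.1}$$
The method of stationary phase (see [BKY, §8]) gives
$$\hat\Psi(t)=T^{-1/2}\Omega(t/T)e^{-iT\phi(t/T)}+O(T^{-1}).$$
Here $\phi'(\tau)$ is the stationary point, that is, the solution $\xi$ of $\cosh(\xi/2)=1/\tau$ with the sign of the piece. So (2.3) holds. The supremum and the total variation of $\Omega$ are $O(\Delta^{-1/4})$. The error term contributes $O(\mathcal L^4)$ to (6.6).

By a *polynomial of length $N$* we mean a sum $\sum_{n\asymp N}c(n)n^{-1/2-it}$ with $c(n)\ll1$. Define
$$I(\mathbf N)=\sup\,T^{-1}\Big|\int_{J'}e^{-iT\phi(t/T)}F_1F_2\overline{F_3F_4}\,dt\Big|,$$
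the supremum being over intervals $J'\subset J$ and polynomials $F_j$ of length $N_j$.

The coefficients of $F_1F_2$ and of $F_3F_4$ have $\ell^2$-norm $O(\mathcal L^{3/2})$. Theorem 2 therefore shows, under (7.1), that
$$I(\mathbf N)\ll\mathcal L^{-20}\qquad\text{if }N_1N_2\le T/Z^2.\tag{7.2}$$

*Reflections.* In (6.7) apply the functional equation $\zeta(s)=\chi(s)\zeta(1-s)$, together with
$$\chi(\tfrac12+it+iy)=\chi(\tfrac12+it)(t/2\pi)^{-iy}+O((1+y^2)/t).$$
This gives, for $t\in J$,
$$S_j(t)=\chi(\tfrac12+it)\sum_{n\asymp T_1/N_j}w_j\Big(\frac t{2\pi N_jn}\Big)n^{-1/2+it}+O(T^{-5/6+\varepsilon}).$$
By Mellin inversion, the sum is an integral against $\tilde w_j(y)$ of $(t/2\pi N_j)^{-iy}$ times the conjugate of a polynomial of length $T_1/N_j$.

Apply this to both $S_i$ and $S_j$, where $i\in\{1,2\}$ and $j\in\{3,4\}$. The factors $\chi$ cancel in (6.6), and the pair of lengths $(N_i,N_j)$ is replaced by $(T_1/N_j,T_1/N_i)$. We call this a *reflection*. It preserves (7.1).

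Let $\mathbf N'$ arise from $\mathbf N$ by at most two reflections, on disjoint pairs. Removing $\Omega$ and the factors $t^{iy}$ by partial integration, we find that (6.6) is
$$\ll T^{1/2}\big(\Delta^{-1/4}I(\mathbf N')+T^{-1/4}\big).\tag{7.3}$$

If some such $\mathbf N'$ has $N_1'N_2'\le T/Z^2$, then (7.2) applies. All these boxes, over all pieces, contribute $O(T^{1/2})$.

For any other box we have
$$N_1N_2>T/Z^2,\qquad N_3N_4<TZ^2,\qquad N_j/N_i<Z^2\quad(i\in\{1,2\},\ j\in\{3,4\}).$$
Together with (7.1), these inequalities imply that
$$Z^{-4}\le N_j/\sqrt T\le Z^4\qquad(1\le j\le4).\tag{7.4}$$

*The remaining boxes.* For a box satisfying (7.4), put
$$\mu_1=\log(N_1N_3/T_1),\qquad\mu_2=\log(N_2N_4/T_1).$$
Reflect the pair $(1,3)$ if $\mu_1>0$, and the pair $(2,4)$ if $\mu_2>0$. The new lengths satisfy
$$N_j'\le Z^5\sqrt T,\qquad N_1'N_3'\le Te^{-|\mu_1|},\qquad N_2'N_4'\le Te^{-|\mu_2|}.$$

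Let $F_j$ be polynomials of length $N_j'$. Write $F_1\overline{F_3}=D_1+E_1$, where $D_1$ consists of the terms with $(n_1,n_3)\le Z^{12}$. Write $F_2\overline{F_4}=D_2+E_2$ in the same way. By Möbius inversion,
$$E_1=\sum_{q>Z^{12}}\frac{\varrho(q)}qF_{1,q}\overline{F_{3,q}},\qquad\varrho(q)=\sum_{e\mid q,\ e>Z^{12}}\mu(q/e)\ll d(q),$$
where $F_{j,q}$ is a polynomial of length $N_j'/q$. The same holds for $E_2$. Now
$$F_1F_2\overline{F_3F_4}-D_1D_2=E_1F_2\overline{F_4}+F_1\overline{F_3}E_2-E_1E_2.$$
The right side is a combination, with coefficients of total size $O(\mathcal L^4)$, of products with lengths
$$(N_1'/q,\ N_2'/q',\ N_3'/q,\ N_4'/q'),\qquad qq'>Z^{12}.$$
Each of these satisfies (7.1) and the condition in (7.2). So the right side contributes $O(\mathcal L^{-16})$ to $I(\mathbf N')$.

Next write $D_1=\sum c(a/b)(a/b)^{-it}$, over reduced fractions. These satisfy
$$a/b\asymp N_1'/N_3',\qquad N_1'Z^{-12}\ll a\ll N_1',\qquad b\ll N_3'.$$
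The common factor of $n_1$ and $n_3$ is $\asymp N_1'/a$, whence $c(a/b)\ll(ab)^{-1/2}$. Also $\log(a/b)$ is at distance $\gg1/(aN_3')$ from the other frequencies. By (2.5),
$$\int_J|D_1|^2dt\ll\sum_a\frac{\Delta T+aN_3'}a\ll T\big(\Delta\Lambda+e^{-|\mu_1|}\big).$$
The same argument applies to $D_2$. Cauchy's inequality gives
$$I(\mathbf N')\ll\big(\Delta\Lambda+e^{-|\mu_1|}\big)^{1/2}\big(\Delta\Lambda+e^{-|\mu_2|}\big)^{1/2}+\mathcal L^{-16}.$$

Since $N_3N_4/N_1N_2$ is fixed up to a constant factor by the piece, a box is determined by $N_1,\mu_1,\mu_2$ up to $O(1)$ choices. By (7.4), each of these three parameters takes $O(\Lambda)$ values, and the values of each $\mu_i$ are spaced by $\log2$. Hence
$$\sum_{\mathbf N}I(\mathbf N')\ll\Lambda\big(\Lambda(\Delta\Lambda)^{1/2}+1\big)^2\ll\Delta\Lambda^4+\Lambda.$$

Finally we insert this in (7.3), sum over the pieces, and add (6.8). Since $\Lambda^3\ge\mathcal L^2$, we obtain
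$$T^{-1/2}\mathcal S\ll\mathcal L^2+\sum_{\Delta\ge\mathcal L^{-8}}\big(\Delta^{3/4}\Lambda^4+\Delta^{-1/4}\Lambda\big)\ll\Lambda^4+\mathcal L^2\Lambda\ll\Lambda^4.$$
This is (6.4). In view of (6.3) and (2.1), Theorem 1 is proved. ∎

## REFERENCES

[BF] O. Balkanova and D. Frolenkov, 'Moments of L-functions and the Liouville–Green method', *J. Eur. Math. Soc.* **23** (2021), 1333–1380.

[BKY] V. Blomer, R. Khan and M. Young, 'Distribution of mass of holomorphic cusp forms', *Duke Math. J.* **162** (2013), 2609–2644.

[CFKRS] J.B. Conrey, D.W. Farmer, J.P. Keating, M.O. Rubinstein and N.C. Snaith, 'Integral moments of L-functions', *Proc. London Math. Soc.* **91** (2005), 33–104.

[CI] J.B. Conrey and H. Iwaniec, 'The cubic moment of central values of automorphic L-functions', *Ann. of Math.* **151** (2000), 1175–1216.

[CSTWZ] A.M. Childs, Y. Su, M.C. Tran, N. Wiebe and S. Zhu, 'Theory of Trotter error with commutator scaling', *Phys. Rev. X* **11** (2021), 011020.

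[D] D. Dolgopyat, 'On mixing properties of compact group extensions of hyperbolic systems', *Israel J. Math.* **130** (2002), 157–205.

[DN] C.M. Dawson and M.A. Nielsen, 'The Solovay–Kitaev algorithm', *Quantum Inf. Comput.* **6** (2006), 81–95.

[F] D. Frolenkov, 'The cubic moment of automorphic L-functions in the weight aspect', *J. Number Theory* **207** (2020), 247–281.

[FP] A. de Faveri and M. Pandey, 'The sixth moment of the Riemann zeta function', arXiv:2610.01035.

[I] A. Ivić, 'On the moments of Hecke series at central points', *Funct. Approx. Comment. Math.* **30** (2002), 49–82.

[IM] A. Ivić and Y. Motohashi, 'On the fourth power moment of the Riemann zeta-function', *J. Number Theory* **51** (1995), 16–45.

[KS] J.P. Keating and N.C. Snaith, 'Random matrix theory and L-functions at s = 1/2', *Comm. Math. Phys.* **214** (2000), 91–110.

[Mo] Y. Motohashi, 'An explicit formula for the fourth power mean of the Riemann zeta-function', *Acta Math.* **170** (1993), 181–220.

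[MV] H.L. Montgomery and R.C. Vaughan, 'Hilbert's inequality', *J. London Math. Soc.* (2) **8** (1974), 73–82.

[P] Z. Peng, 'Zeros and central values of automorphic L-functions', Ph.D. thesis, Rutgers University, 2001.

[Q] Z. Qi, 'Proof of the strong Ivić conjecture for the cubic moment of Maass-form L-functions', arXiv:2201.03198.
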